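\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma-notation}[theorem]{Lemma-Notation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Quantization of Poisson algebras of PBW type over Laurent polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Poisson bracket on a polynomial algebra is of PBW type if it is log-canonical up to terms of lower degree. Examples include all Poisson-CGL extensions and the symmetric algebras of Lie algebras. In general such a bracket has neither a torus action nor an Ore presentation. Let $\kk$ be a field of characteristic $0$ and let $L=\kk[q^{\pm1}]$. We prove that every Poisson algebra of PBW type whose log-canonical coefficients are even integers is the semiclassical limit of an $L$-algebra with a PBW basis. For arbitrary integer coefficients the same holds after adjoining $q^{1/2}$. We classify these quantizations after inverting the $q$-integers, and we show that they account for all the corresponding PBW algebras at every value of $q$ that is not a root of unity. The main tool is a formality isomorphism that is rational in $q$ and equal to the identity at $q=1$. It is obtained from Kontsevich's by removing the square root from Duflo's formula with the help of graph cocycles.
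\end{abstract}
\maketitle

\section{Introduction}\label{sec-int}

\subsection{Introduction}

We quantize a large class of Poisson polynomial algebras with coefficients that are Laurent polynomials in the parameter. Throughout, $\kk$ is a field of characteristic $0$ and $L=\kk[q^{\pm1}]$. The notion of quantization is the one used by Y.~Mi in \cite{Mi}.

\begin{definition}
Let $\cA$ be an $L$-algebra, free over $L$, with $\cA/(q-1)\cA$ commutative. The operation $(ab-ba)/(q-1)$ makes $\cA/(q-1)\cA$ a Poisson algebra, called the semiclassical limit of $\cA$. We call $\cA$ an $L$-quantization of this Poisson algebra. \hfill$\diamond$
\end{definition}

M.~Kontsevich \cite{K1} quantized every Poisson polynomial algebra over $\kk[[\hbar]]$, and he raised the problem of non-formal quantization in \cite{K3}. When a formal quantization is described by finitely many coefficients, Artin approximation produces a family over some algebraic curve, but gives no control over that curve. An $L$-quantization lives over the $q$-line itself, so it can be specialized at every nonzero $q$, including the roots of unity.

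The classical $L$-quantizations come from Lie theory \cite{DK,DP}. Mi \cite{Mi} gave a construction without Lie theory for the symmetric integral Poisson-CGL extensions. These algebras were introduced by K.~Goodearl and M.~Yakimov \cite{GY}, and the symmetric ones were classified by J.-H.~Lu and M.~Matviichuk \cite{LM}. Mi adjoins one variable at a time, using a torus action and the homogeneous prime elements.

In another direction, M.~Matviichuk, B.~Pym and T.~Schedler \cite{MPS} determined the quadratic deformations of a skew polynomial ring whose parameters come from a generic matrix of corank one. They showed that the non-toric deformations are unobstructed, and identified the filtered ones with Kontsevich's quantizations. Without such a hypothesis the deformations are obstructed: for the zero matrix, the problem already contains the classification of Lie algebras. The agreement of Hochschild and Poisson cohomology for skew polynomial rings is studied in \cite{LR,To,MPS}.

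Here we assume only that the bracket is log-canonical up to lower terms, with integer coefficients. No torus action, Ore presentation, nilpotence or nondegeneracy is required.

\subsection{Main results}\label{subsec-mai}

Fix $0\le r\le n$, let $e_1,\dots,e_n$ be the standard basis of $\ZZ^n$, and set
\[
M=\{a\in\ZZ^n: a_1,\dots,a_r\ge0\},\qquad
A=\kk[M]=\kk[x_1,\dots,x_r,x_{r+1}^{\pm1},\dots,x_n^{\pm1}].
\]
The main case is $r=n$. Fix a linear map $w:\ZZ^n\to\ZZ$ with $w(e_i)>0$ for $i\le r$ and $w(e_i)=0$ for $i>r$. We call $w(a)$ the degree of $a$ and of $x^a$. Let $\lambda=(\lambda_{ij})$ be a skew-symmetric integer matrix.

\begin{definition}
A Poisson bracket on $A$ is of PBW type with matrix $\lambda$ if
\begin{equation}\label{eq-poi}
\{x_i,x_j\}=\lambda_{ij}x_ix_j+\sum_{w(a)<w(e_i+e_j)}c_{ij}^a\,x^a,\qquad i<j .
\end{equation}
The lower weights of the bracket are the vectors $a-e_i-e_j$ with $c_{ij}^a\ne0$. \hfill$\diamond$
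\end{definition}

Every Poisson-CGL extension, symmetric or not, has the form \eqref{eq-poi} if the $w(e_j)$ increase fast enough. So does the symmetric algebra of a Lie algebra. The dual Poisson group of a semisimple group is an example with $r<n$, by the filtration of \cite{DK,DP}. A small example with no diagonal torus action is given by $\{x_1,x_2\}=2x_1x_2+x_3$ and its cyclic permutations.

The quantum counterparts are the algebras of solvable type of \cite{KW}.

\begin{definition}
Let $R'$ be a commutative $L$-algebra. A PBW algebra over $R'$ with matrix $\lambda$ is an $R'$-algebra with elements $X_1,\dots,X_n$, where $X_j$ is invertible for $j>r$, such that

1) the monomials $X^a=X_1^{a_1}\cdots X_n^{a_n}$, $a\in M$, form an $R'$-basis;

2) there are $C_{ij}^a\in R'$ with
\begin{equation}\label{eq-qua}
X_iX_j=q^{\lambda_{ij}}X_jX_i+\sum_{w(a)<w(e_i+e_j)}C_{ij}^a\,X^a,\qquad i<j .
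\end{equation}
It is called a quantum PBW algebra if every $C_{ij}^a$ lies in $(q-1)R'$. \hfill$\diamond$
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $A$ carry a Poisson bracket of PBW type whose matrix $\lambda$ has even entries. Then $A$ has an $L$-quantization $\cA$ that is a quantum PBW algebra with matrix $\lambda$, with $X_i$ reducing to $x_i$. Moreover,

1) if $C_{ij}^a\ne0$, then $a-e_i-e_j$ is a sum of lower weights of the bracket, so every group of diagonal Poisson automorphisms of $A$ acts on $\cA$;

2) every Casimir element of $A$ is the image of a central element of $\cA$.
\end{theorem}

If the entries of $\lambda$ are arbitrary integers, we apply Theorem \ref{main} to twice the bracket and call the variable $q^{1/2}$. This gives a PBW algebra over $\kk[q^{\pm1/2}]$ with matrix $\lambda$, in which $(ab-ba)/(q-1)$ recovers the bracket at $q^{1/2}=1$. In either case the specialization at any nonzero value of the variable is a noetherian domain, since its associated graded ring is a localized skew polynomial ring.

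We also determine all the quantizations. Let
\[
[m]=\frac{q^m-1}{q-1},\qquad R=L\big[\,[m]^{-1}: m\ge1\big]\subset\kk(q).
\]
Two brackets of PBW type, or two PBW algebras, are called equivalent if they are related by an isomorphism sending each generator to the corresponding generator plus terms of lower degree.

\begin{theorem}\label{class}
Let $\lambda$ have even entries.

1) There is a bijection between the equivalence classes of $R$-linear Poisson brackets of PBW type on $A\otimes R$ and those of quantum PBW algebras over $R$, both with matrix $\lambda$. It takes a bracket $\pi$ to an algebra with semiclassical limit $\pi|_{q=1}$.

2) Let $q_0\in\kk^\times$ not be a root of unity. Every PBW algebra over $\kk=L/(q-q_0)$ with matrix $\lambda$ is isomorphic to $\cA/(q-q_0)\cA$ for a quantum PBW algebra $\cA$ over $L$. In particular, it has a semiclassical limit.
\end{theorem}

Part 1) is Kontsevich's classification of star products, for this class of brackets, with rational functions of $q$ in place of formal power series.

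\subsection{Quantization procedure}\label{subsec-pro}

Write the bracket as $\pi_0+\pi'$, where $\pi_0$ is log-canonical. Then $\pi'$ is a Maurer--Cartan element of the Poisson complex of $\pi_0$. We transport it to the Hochschild complex of the skew polynomial ring by an $L_\infty$-morphism defined over $R$ (Theorem \ref{formality}). This gives relations \eqref{eq-qua} over $R$, and a rescaling of the generators clears the denominators. The $L_\infty$-morphism is constructed in three steps.

1) After taking the product with a formal symplectic disc, $\pi_0$ becomes affine-linear. Kontsevich's theorem then gives a morphism over Laurent series in $\hbar=\log q$, whose action on cohomology is given by Duflo's formula. This action involves $\hbar$ and square roots of $q$-integers.

2) The odd wheel cocycles of the graph complex provide a torus of symmetries of the Poisson complex. This torus removes the square roots.

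3) Once the action on cohomology is rational, the remaining freedom is unipotent. Closedness of unipotent orbits removes $\hbar$ and brings the morphism down to $R$.

That odd wheels modify Duflo's formula is an observation of Kontsevich \cite{K2}, developed by T.~Willwacher \cite{Wi}. Step 3) is related to the descent of formality in \cite{GNPR} and to the study of formality in families in \cite{Lun}.

\subsection{Notation}\label{subsec-not}

From now on $\lambda$ has even entries. We put $t=q-1$, $\lambda(a,b)=\sum\lambda_{ij}a_ib_j$, and $e_J=\sum_{j\in J}e_j$ for $J\subset[1,n]$. The element $[m]$ is a unit of $R$ for every integer $m\neq0$, and $R/tR=\kk$.

All complexes are graded by weights in $\ZZ^n$, where $x^a$ has weight $a$, and all operations and morphisms preserve weights. A $p$-vector field or a $p$-cochain $\alpha$ has cohomological degree $|\alpha|=p-1$. Hochschild cochains are normalized.

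An $L_\infty$-structure on $V$ is a codifferential $Q$ on the coalgebra $\cS(V)=\operatorname{Sym}^{\ge1}(V[1])$. An isotopy is an $L_\infty$-isomorphism whose linear part is the identity. If $g$ is a linear automorphism of $V$, then $g\cdot Q$ denotes the structure transported by $g$.

We use minimal models as in \cite[\S4]{K1}. Over a field, suppose that the complex $V$ is a direct sum $H\oplus H'$, where $H$ has zero differential and $H'$ is acyclic. Then $Q$ is isotopic to the direct sum of a minimal structure on $H$ and the complex $H'$ with zero brackets. Hence two structures with this differential are isotopic if they are joined by a chain of quasi-isomorphisms inducing the identity of $H$.

Kontsevich's weights are real numbers, so we fix a field $\kk'$ containing $\kk$ and $\mathbb R$. Let $F$ be an algebraic closure of $\kk'((\hbar))$, and embed $R$ in $F$ by $q=e^\hbar$. The element $\tau=\hbar/t$ is transcendental over $\kk(q)$.

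\section{Log-canonical Poisson structures}\label{sec-poi}

\subsection{Preliminaries}

Let $V=\bigoplus_\theta V_\theta$ be the space of polyvector fields on $\operatorname{Spec}A$. Put $\xi_j=x_j\partial_{x_j}$ and $\xi_J=\xi_{j_1}\wedge\dots\wedge\xi_{j_p}$ for $J=\{j_1<\dots<j_p\}$, so that $\xi_J(x_{j_1},\dots,x_{j_p})=x^{e_J}$. The $x^\theta\xi_J$ with $\theta+e_J\in M$ form a basis of $V_\theta$. Thus $V_\theta$ is finite dimensional, and it is nonzero exactly when $\theta_i\ge-1$ for all $i\le r$. In that case the condition on $J$ is
\[
J\supset I(\theta):=\{i\le r:\theta_i=-1\}.
\]

Let $\pi_0=\sum_{i<j}\lambda_{ij}\xi_i\wedge\xi_j$. The Schouten bracket and $d_0=[\pi_0,\cdot\,]$ make $V$ a dg Lie algebra, whose $L_\infty$-structure we denote by $Q_0$. With the even integers $m_j=m_j(\theta)=\lambda(e_j,\theta)$, one has
\begin{equation}\label{eq-d0}
d_0(x^\theta\xi_J)=\sum_j m_j\,x^\theta\xi_j\wedge\xi_J .
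\end{equation}
Here and in \eqref{eq-dq} we suppress the same conventional sign, which depends only on $|J|$.

\begin{definition}
Following \cite{MPS}, a weight $\theta$ with $V_\theta\ne0$ is called contributing if $m_j(\theta)=0$ for all $j\notin I(\theta)$. We denote by $H$ the sum of the $V_\theta$ with $\theta$ contributing, and by $H'$ the sum of the remaining $V_\theta$. \hfill$\diamond$
\end{definition}

By \eqref{eq-d0}, $d_0$ vanishes on $H$ and $H'$ is acyclic. We give $H$ the minimal $L_\infty$-structure induced by $Q_0$.

\subsection{An affine-linear model}\label{subsec-lin}

Let $u=(u_1,\dots,u_{2n})$ be coordinates with a constant nondegenerate Poisson structure $\omega$ over $\mathbb Q$. Choose linear functions $h_1,\dots,h_n$ of $u$ with $\{h_i,h_j\}=-\lambda_{ij}$. For instance, in Darboux coordinates with $\{u_i,u_{n+j}\}=\delta_{ij}$, take $h_i=u_{n+i}-\frac12\sum_k\lambda_{ik}u_k$. Put $h_\theta=\sum\theta_ih_i$, and let $\eta_j=\{h_j,\cdot\,\}$, a constant vector field in $u$.

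Equip $\cO=A\otimes\kk'[[u]]$ with the product Poisson structure $\widetilde\pi_0=\pi_0+\omega$, where $u$ has weight $0$. Let $\widetilde V$ be the dg Lie algebra of polyvector fields in $x,u$ with coefficients in $\cO$ and differential $[\widetilde\pi_0,\cdot\,]$. Introduce new coordinates $(z,u)$ by
\[
z_j=x_je^{h_j},\qquad j\in[1,n].
\]

\begin{lemma}\label{linear}
1) In the coordinates $(z,u)$ one has $\widetilde\pi_0=\omega+\sum_jz_j\partial_{z_j}\wedge\eta_j$.

2) The inclusion $V\otimes\kk'\to\widetilde V$ is a quasi-isomorphism of dg Lie algebras.

3) In the coordinates $(z,u)$ one has $\xi_j=z_j\partial_{z_j}$ and $x^\theta=e^{-h_\theta}z^\theta$. The vector field $\eta_j$ multiplies the coefficients of any element of $V_\theta$ by $m_j(\theta)$.
\end{lemma}

\begin{proof}
We have $\{z_i,z_j\}=(\lambda_{ij}+\{h_i,h_j\})z_iz_j=0$ and $\{z_j,f(u)\}=z_j\eta_j(f)$, which gives 1). The complex $\widetilde V$ is the tensor product of $V$ and the Poisson complex of $\omega$. The latter is isomorphic to the de Rham complex of $\kk'[[u]]$, so 2) follows from the Poincar\'e lemma. Part 3) follows from $\eta_j(-h_\theta)=\lambda(e_j,\theta)$.
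\end{proof}

\subsection{Symmetries from odd wheels}\label{subsec-whe}

Once linear coordinates are fixed, a graph with ordered edges defines an operation on polyvector fields, with one argument placed at each vertex. One sums over all orientations of the edges. An oriented edge removes a factor $\partial_v$ from the argument at its tail and applies $\partial_v$ to the coefficients of the argument at its head, summed over the coordinates $v$. One then multiplies the results and symmetrizes in the arguments.

\begin{theorem}[{\cite{K4}, \cite[Proposition 9.1, Appendix F]{Wi}, \cite{CGV}}]\label{wheel}
For every odd $l\ge3$ there is a linear combination $\Gamma_l$ of graphs with $l+1$ vertices and $2l$ edges such that

1) the graphs have no loops or multiple edges, and each stays connected when any one vertex is removed;

2) the wheel with $l$ spokes is nonzero and occurs with nonzero coefficient;

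3) the operation defined by $\Gamma_l$ is an $L_\infty$-derivation of the Lie algebra of polyvector fields with the Schouten bracket.
\end{theorem}

\begin{proposition}\label{der}
For every odd $l\ge3$, the $L_\infty$-algebra $H\otimes\kk'$ has an $L_\infty$-derivation whose linear part acts on $H_\theta$ by the scalar $\sum_jm_j(\theta)^l$.
\end{proposition}

\begin{proof}
Let $\Gamma_l$ act in the coordinates $(z,u)$, and twist it by $\widetilde\pi_0$. This gives operations
\[
D_k(\alpha_1,\dots,\alpha_k)=\frac{1}{(l+1-k)!}\,\Gamma_l(\alpha_1,\dots,\alpha_k,\widetilde\pi_0,\dots,\widetilde\pi_0),\qquad 0\le k\le l+1 .
\]
Since $\widetilde\pi_0$ is affine-linear, a vertex carrying it receives at most one edge. It also emits at most two. As $2l>l+1$, we get $D_0=0$. Hence $D=(D_k)_{k\ge1}$ is an $L_\infty$-derivation of $\widetilde V$. It preserves weights, because the torus acts linearly on $(z,u)$ and fixes $\widetilde\pi_0$.

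Consider an oriented graph contributing to $D_1(\alpha)$. At most $l$ edges end at the $l$ copies of $\widetilde\pi_0$, so at least $l$ edges end at $\alpha$. There are no multiple edges, so each copy sends exactly one edge to $\alpha$. The other $l$ edges join the copies to each other, and each copy receives one of them and emits one. They form a union of cycles. By 1) of Theorem \ref{wheel} there is only one cycle, so the graph is the wheel with hub $\alpha$.

By 1) of Lemma \ref{linear}, all the rim vertices carry the same term $z_j\partial_{z_j}\wedge\eta_j$, and the spokes apply $\eta_j^l$ to the coefficients of $\alpha$. The contributing orientations are permuted transitively by the automorphisms of the wheel. These are even on the edges, since the wheel is nonzero, so the contributions add. Thus $D_1$ is a nonzero constant times $\sum_j\eta_j^l$. By 3) of Lemma \ref{linear} we may normalize $D$ so that $D_1$ acts on $V_\theta$ by $\sum_jm_j^l$.

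By 2) of Lemma \ref{linear}, $H\otimes\kk'$ is a minimal model of $\widetilde V$. Choose $L_\infty$-quasi-isomorphisms $i:H\otimes\kk'\to\widetilde V$ and $p:\widetilde V\to H\otimes\kk'$ with $pi=\mathrm{id}$, where $i$ has the inclusion as its linear part. Over $\kk'[\epsilon]/(\epsilon^2)$, the composite $p(1+\epsilon D)i$ is an automorphism that reduces to the identity. Its $\epsilon$-coefficient is the required derivation.
\end{proof}

\section{Skew polynomial rings}\label{sec-qua}

\subsection{The Hochschild complex}

For a commutative $L$-algebra $R'$, give $A\otimes R'$ the product
\[
x^a*x^b=q^{\lambda(a,b)/2}x^{a+b}.
\]
The same formula makes sense for all $a,b\in\ZZ^n$. Let $C(R')=\bigoplus_\theta C_\theta(R')$ be the dg Lie algebra spanned by the $R'$-linear Hochschild cochains that are homogeneous for the weight. A $p$-cochain of weight $\theta$ can be written uniquely as
\begin{equation}\label{eq-f}
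\varphi(x^{a_1},\dots,x^{a_p})=f_\varphi(a_1,\dots,a_p)\;x^\theta*x^{a_1}*\dots*x^{a_p},
\end{equation}
where $f_\varphi:M^p\to R'$ vanishes unless $\theta+\sum a_i\in M$. Define
\[
\rho(\varphi)=\sum_{J=\{j_1<\dots<j_p\}}\ \sum_{\sigma\in S_p}\sgn(\sigma)f_\varphi(e_{j_{\sigma(1)}},\dots,e_{j_{\sigma(p)}})\;x^\theta\xi_J\ \in V_\theta\otimes R'.
\]

\begin{lemma}\label{koszul}
The map $\rho$ is a chain map to $V\otimes R'$ with the differential
\begin{equation}\label{eq-dq}
\ell_1(x^\theta\xi_J)=\sum_j(q^{m_j}-1)\,x^\theta\xi_j\wedge\xi_J .
\end{equation}
It is part of a deformation retraction, with a section $\iota_1$, that preserves weights and is natural in $R'$.
\end{lemma}

\begin{proof}
Since $x^a*x^\theta=q^{\lambda(a,\theta)}x^\theta*x^a$, the Hochschild differential sends $f=f_\varphi$ to
\[
q^{\lambda(a_0,\theta)}f(a_1,\dots,a_p)+\sum_{i=1}^p(-1)^if(\dots,a_{i-1}+a_i,\dots)+(-1)^{p+1}f(a_0,\dots,a_{p-1}).
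\]
The middle terms cancel under antisymmetrization, which gives \eqref{eq-dq}.

The map $\rho$ is dual to the inclusion of the Koszul bimodule resolution of $(A\otimes L,*)$ in the normalized bar resolution. The Koszul resolution is spanned by the $q$-antisymmetrized tensors in $x_1,\dots,x_n$, and it is exact because it is a twist of the commutative one. In each homological degree it is a summand with a free graded complement. The quotient is a bounded below acyclic complex of free graded bimodules, so it is contractible. Hence the inclusion is a graded deformation retract. Now take bimodule homomorphisms into $A\otimes R'$.
\end{proof}

Homotopy transfer \cite[\S10.3]{LV} gives an $L_\infty$-structure $\ell=(\ell_k)_{k\ge1}$ on $V\otimes R'$, together with $L_\infty$-quasi-isomorphisms
\[
\iota:(V\otimes R',\ell)\longrightarrow C(R'),\qquad \rho_\infty:C(R')\longrightarrow(V\otimes R',\ell).
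\]
Their linear parts are $\iota_1$ and $\rho$, and $\rho_\infty\iota=\mathrm{id}$. All of these are natural in $R'$.

\begin{lemma-notation}\label{mu}
The operations $\mu_k=t^{k-2}\ell_k$, $k\ge1$, define an $L_\infty$-structure $\mu$ on $V\otimes R$ that reduces to $Q_0$ at $q=1$. The map $\alpha\mapsto t^{|\alpha|}\alpha$ is an isomorphism from $\mu$ to $\ell$ when $t$ is inverted. An element $\alpha$ with $|\alpha|=1$ satisfies the Maurer--Cartan equation for $\mu$ if and only if $t\alpha$ satisfies it for $\ell$.
\end{lemma-notation}

\begin{proof}
By \eqref{eq-dq}, $\mu_1=\sum_j[m_j]\,\xi_j\wedge$ on $V_\theta$. This is defined over $R$ and reduces to $d_0$. At $q=1$ we have $\ell_1=0$, so $\ell_2$ is the Gerstenhaber bracket on the Hochschild cohomology of $A$, which is the Schouten bracket. The $\mu_k$ with $k\ge3$ vanish at $q=1$. The other assertions hold because $\ell_k$ has cohomological degree $2-k$.
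\end{proof}

\subsection{Comparison over Laurent series}\label{subsec-com}

Let $\mathfrak g$ be a finite dimensional Lie algebra. Let $\star_K$ be Kontsevich's star product for its linear Poisson structure $\gamma$, and let $U_\hbar(\mathfrak g)$ be the enveloping algebra of the bracket $\hbar[\ ,\ ]$. Twisting the formality morphism of \cite{K1} by $\hbar\gamma$ gives an $L_\infty$-morphism $\mathcal U$. It goes from polyvector fields with differential $\hbar[\gamma,\cdot\,]$ to polydifferential operators with the Hochschild differential of $\star_K$. Modulo $\hbar$, its linear part $\mathcal U_1$ is the Hochschild--Kostant--Rosenberg (HKR) map. Put
\[
s(m)=\frac{\sinh(\hbar m/2)}{\hbar m/2},\qquad s(0)=1,\qquad \mathsf J(y)=\det\nolimits_{\mathfrak g}s(\operatorname{ad}y),\quad y\in\mathfrak g .
\]

\begin{theorem}[{\cite[\S8]{K1}, \cite{Sh}, \cite{PT}}]\label{duflo}
1) The Duflo map $\mathrm{sym}\circ\mathsf J^{1/2}(\partial)$ is an algebra isomorphism from $(S(\mathfrak g)[[\hbar]],\star_K)$ to $U_\hbar(\mathfrak g)$.

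2) For a $p$-vector field $\alpha$ and $v_1,\dots,v_p\in\mathfrak g$,
\[
\sum_{\sigma\in S_p}\sgn(\sigma)\,\mathcal U_1(\alpha)(v_{\sigma(1)},\dots,v_{\sigma(p)})=\alpha(v_1,\dots,v_p).
\]
\end{theorem}

Since we use 2) at the level of cochains, we recall why it holds. Each ground vertex receives exactly one edge, because the $v_i$ are linear. After antisymmetrization the ground vertices run independently over the real line, and each integrates out with a factor $1$. A copy of $\gamma$ that was joined to a ground vertex is left with at most one incoming and at most one outgoing edge, and then the weight vanishes by \cite[\S7.3]{K1}. In the remaining graphs the copies of $\gamma$ form wheels with hub $\alpha$. Their weights vanish by \cite{Sh}, so only the HKR term survives.

\begin{proposition}\label{formal}
There is a chain of $L_\infty$-quasi-isomorphisms from $(V\otimes F,Q_0)$ to $(V\otimes F,\mu)$ that induces on cohomology the map
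\[
\alpha\longmapsto\tau^{|\alpha|}\prod_{j=1}^ns(m_j(\theta))^{1/2}\,\alpha,\qquad\alpha\in H_\theta .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: two star products on $\cO$.} Let $\star$ be the tensor product of $*$, with $q=e^\hbar$, and the Moyal product of $\omega$. It is bidifferential in each order of $\hbar$. Since $e^{h_a}\star e^{h_b}=q^{-\lambda(a,b)/2}e^{h_{a+b}}$, we have
\begin{equation}\label{eq-z}
z^a\star z^b=z^{a+b},\qquad x^\theta=e^{-h_\theta}\star z^\theta ,
\end{equation}
where for general $a,b,\theta$ we invert all the $x_j$.

By Lemma \ref{linear}, the span $\mathfrak g$ of $1$, the $u_k$ and the $z_j$ is a Lie algebra under the Poisson bracket. One checks that $v\star v'-v'\star v=\hbar\{v,v'\}$ for $v,v'\in\mathfrak g$. We apply Theorem \ref{duflo} to $\mathfrak g$ and set the central element equal to the constant $1$. This is allowed because no derivative in that direction occurs. The operator $\mathsf J^{1/2}(\partial)$ becomes $\prod_js(\eta_j)^{1/2}$.

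Let $\mathrm{sym}_\star$ send a monomial in $z,u$ to the corresponding symmetrized $\star$-monomial. It is a differential operator in each order of $\hbar$. Indeed, the equation $\frac{d}{d\zeta}\exp_\star(\zeta v)=v\star\exp_\star(\zeta v)$ shows recursively that each $\hbar$-coefficient of $e^{-v}\exp_\star(v)$ is polynomial in $v\in\mathfrak g$. Therefore
\[
E=\mathrm{sym}_\star\circ\prod_js(\eta_j)^{1/2}
\]
is defined on $\cO[[\hbar]]$. It preserves weights, fixes $\mathfrak g$, and is the identity modulo $\hbar$. The identities in Theorem \ref{duflo} are identities between polydifferential operators, so they extend from polynomials to $\cO$. In particular, $E$ is an isomorphism from $\star_K$ to $\star$.

\emph{Step 2: the chain.} Let $\widetilde D$ be the dg Lie algebra of polydifferential cochains of $(\cO[[\hbar]],\star)$. Let $D$ be that of $((A\otimes\kk')[[\hbar]],*)$. We complete these and $\widetilde V$ $\hbar$-adically in each weight. Transporting $\mathcal U$ by $E$ gives an $L_\infty$-morphism
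\[
\mathcal U':(\widetilde V,\hbar[\widetilde\pi_0,\cdot\,])\longrightarrow\widetilde D .
\]
It is a quasi-isomorphism, since it is one modulo $\hbar$. For the same reason $\rho:D\to(V\otimes\kk'[[\hbar]],\ell_1)$ is a quasi-isomorphism. By Lemma \ref{koszul}, so is the natural map $D\otimes F\to C(F)$.

Define a morphism of dg Lie algebras $\kappa:D\to\widetilde D$ by
\[
(\kappa\varphi)(a_1f_1,\dots,a_pf_p)=\varphi(a_1,\dots,a_p)\,(f_1\star\dots\star f_p),\qquad a_i\in A,\ f_i\in\kk'[[u]].
\]
After extending scalars to $F$, we obtain
\begin{equation}\label{eq-chain}
(V,Q_0)\longrightarrow\widetilde V\xrightarrow{\ \mathcal U'\circ\hbar^{|\cdot|}\ }\widetilde D\xleftarrow{\ \kappa\ }D\longrightarrow C(F)\xleftarrow{\ \iota\circ t^{|\cdot|}\ }(V,\mu).
\end{equation}
Every arrow except $\kappa$ is already known to be a quasi-isomorphism.

\emph{Step 3: the map on cohomology.} Let $\theta$ be contributing and $\alpha=x^\theta\xi_J\in H_\theta$. Choose a cocycle $\varphi\in D_\theta$ with $\rho(\varphi)=\alpha$. We claim that
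\begin{equation}\label{eq-claim}
[\mathcal U'_1(\alpha)]=\prod_js(m_j)^{1/2}\,[\kappa\varphi]
\end{equation}
in the cohomology of $\widetilde D$.

Let $\widetilde\rho$ be the antisymmetrized restriction of cochains to the span of the $z_j$ and $u_k$. It is a chain map to the Chevalley--Eilenberg complex of $\mathfrak g$ relative to the constants, with values in $\cO[[\hbar]]$. It is a quasi-isomorphism, being one modulo $\hbar$ by the HKR theorem. So it suffices to compare the images of the two cochains under $\widetilde\rho$.

Both images vanish on a tuple containing some $u_k$. For $\kappa\varphi$ this holds because $\varphi$ is normalized, and for $\mathcal U'_1(\alpha)$ by 2) of Theorem \ref{duflo}. Both also vanish on $(z_j)_{j\in J'}$ for $J'\ne J$. Put $b=\theta+e_J$. By \eqref{eq-f} and \eqref{eq-z},
\[
\widetilde\rho(\kappa\varphi)\big((z_j)_{j\in J}\big)=x^\theta\star z^{e_J}=e^{-h_\theta}\star z^b .
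\]
By 2) of Theorem \ref{duflo} and 3) of Lemma \ref{linear},
\[
\widetilde\rho(\mathcal U'_1(\alpha))\big((z_j)_{j\in J}\big)=E(e^{-h_\theta}z^b)=\prod_js(m_j)^{1/2}\;\mathrm{sym}_\star(e^{-h_\theta}z^b).
\]
Now $b_i=0$ for $i\in I(\theta)$. The $z_j$ with $j\notin I(\theta)$ commute with each other, and they commute with $h_\theta$ because $m_j=0$. Hence $\mathrm{sym}_\star(e^{-h_\theta}z^b)=e^{-h_\theta}\star z^b$ when $b\ge0$. The case of negative $b_j$, $j>r$, follows from the polynomial dependence on $b$ in each order of $\hbar$. This proves \eqref{eq-claim}.

Over $F$, both $D$ and $\widetilde D$ are acyclic in the weights that are not contributing. So \eqref{eq-claim} shows that $\kappa$ is a quasi-isomorphism. The formula in the statement follows from \eqref{eq-chain} and \eqref{eq-claim}.
\end{proof}

\section{Quantization of Poisson algebras of PBW type}\label{sec-main}

\subsection{Descent of isotopies}

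The type of a monomial in $\cS(V)$ is the multiset of the weights of its factors. Call a set $\Sigma$ of types closed if it is stable under passing to nonempty submultisets and under replacing a submultiset by its sum. The set of all types is the union of an increasing sequence of finite closed sets.

Let $\Sigma$ be finite and closed. The monomials with type in $\Sigma$ span a finite dimensional subcoalgebra $\cS_\Sigma$, which is preserved by all $L_\infty$-structures and $L_\infty$-morphisms on $V$. The restrictions of isotopies to $\cS_\Sigma$ form a unipotent algebraic group $U_\Sigma$ over $\kk$. The group of all isotopies is the inverse limit of the $U_\Sigma$.

\begin{definition}
Two $L_\infty$-structures on $V\otimes F$ are $\Sigma$-isotopic if their restrictions to $\cS_\Sigma\otimes F$ are conjugate under $U_\Sigma(F)$. \hfill$\diamond$
\end{definition}

\begin{lemma}\label{descent}
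Let $R'\subset F$ be a $\kk$-subalgebra and $Q$ an $L_\infty$-structure on $V\otimes R'$. If $Q$ and $Q_0$ are $\Sigma$-isotopic over $F$ for every finite closed $\Sigma$, then they are isotopic over $R'$.
\end{lemma}

\begin{proof}
Let $Z_\Sigma\subset\operatorname{End}(\cS_\Sigma)$ be the $U_\Sigma$-orbit of $Q_0$, and let $G_\Sigma$ be the stabilizer. Orbits of unipotent groups on affine varieties are closed \cite{Ro}. The restriction of $Q$ satisfies the equations of $Z_\Sigma$ in $F$, hence in $R'$. So it is an $R'$-point of $Z_\Sigma$.

The map $U_\Sigma\to Z_\Sigma$ is a $G_\Sigma$-torsor. In characteristic $0$ a unipotent group is an iterated extension of additive groups, so its torsors over affine schemes are trivial. Hence the set $P_\Sigma$ of elements of $U_\Sigma(R')$ taking $Q_0$ to $Q$ is nonempty. It is a single coset of $G_\Sigma(R')$.

Fix $\Sigma$ and let $\Sigma'\supset\Sigma$ increase. The images of the $G_{\Sigma'}$ in $G_\Sigma$ form a decreasing chain of closed subgroups, which stabilizes. Each $G_{\Sigma'}$ maps onto its image on $R'$-points, again by the triviality of unipotent torsors. So the images of the $P_{\Sigma'}$ in $P_\Sigma$ are eventually nested cosets of one group, and hence equal. By the Mittag-Leffler criterion, $\varprojlim P_\Sigma$ is nonempty.
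\end{proof}

In what follows, an operator given by scalars on $H$ is extended by the identity on $H'$. It then commutes with $d_0$. For a contributing weight $\theta$ and an integer $a>0$, put
\[
N_a(\theta)=\#\{j:m_j(\theta)=a\}-\#\{j:m_j(\theta)=-a\}.
\]

\begin{lemma}\label{torus}
Let $g_a\in F^\times$ for $a>0$, and let $g$ act on $H_\theta$ by $\prod_ag_a^{N_a(\theta)}$. Then $g\cdot Q_0$ and $Q_0$ are $\Sigma$-isotopic for every finite closed $\Sigma$.
\end{lemma}

\begin{proof}
By \S\ref{subsec-not} it suffices to treat the minimal structure on $H$. Consider the algebraic group of weight-preserving automorphisms of the dg coalgebra $(\cS(H)\cap\cS_\Sigma)\otimes F$. Let $G$ be the group of their linear parts. By Proposition \ref{der}, the Lie algebra of $G$ contains the diagonal operators
\[
\sum_jm_j^l=\sum_{a>0}a^lN_a,\qquad l=3,5,7,\dots .
\]
Only finitely many $N_a$ are nonzero on the weights occurring in $\Sigma$. By Vandermonde's determinant, each $N_a$ lies in the Lie algebra of $G$.

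The operator $N_a$ is diagonal with integer entries. As the characteristic is $0$, it follows that $G$ contains $y^{N_a}$ for all $y\in F^\times$. Since $F$ is algebraically closed, $g$ is the linear part of an automorphism. This is equivalent to the assertion.
\end{proof}

\subsection{Formality over rational functions}

\begin{theorem}\label{formality}
There is an $R$-linear $L_\infty$-isomorphism
\[
\Psi:(V\otimes R,Q_0)\longrightarrow(V\otimes R,\mu)
\]
that preserves weights and reduces to the identity at $q=1$. Its linear part acts on $H_\theta$ by
\[
c_\theta=\prod_{j\,:\,m_j(\theta)>0}q^{-m_j/2}\,\frac{[m_j]}{m_j}.
\]
\end{theorem}

\begin{proof}
Each $c_\theta$ is a unit of $R$, because the $m_j$ are even. Let $c$ be the automorphism of $V\otimes R$ given by $c_\theta$ on $H_\theta$, and on $H'$ by
\[
c(x^\theta\xi_J)=\prod_{j\in J\setminus I(\theta),\ m_j\ne0}\frac{[m_j]}{m_j}\;x^\theta\xi_J .
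\]
Then $c\,d_0=\mu_1c$, and $c$ is the identity at $q=1$. Thus $Q=c^{-1}\cdot\mu$ has differential $d_0$ and reduces to $Q_0$ at $q=1$. We show that $Q$ is isotopic to $Q_0$ over $R$.

Let $\nu(\theta)=\#\{j:m_j(\theta)>0\}$. For $m\neq 0$ we have
\[
s(m)=s(-m)=\tau^{-1}q^{-m/2}[m]/m .
\]
Hence $c_\theta=\tau^{\nu(\theta)}\prod_{m_j>0}s(m_j)$. So Proposition \ref{formal} gives a chain of quasi-isomorphisms from $Q_0$ to $Q$ over $F$ that acts on $\alpha\in H_\theta$ by
\[
\tau^{|\alpha|}\,c_\theta^{-1}\prod_js(m_j)^{1/2}=\tau^{|\alpha|-\nu(\theta)}\prod_{a>0}\big(s(a)^{-1/2}\big)^{N_a(\theta)} .
\]
Let $T$ be the operator given by the power of $\tau$ on the right, and $g$ the operator given by the product. By \S\ref{subsec-not}, $Tg\cdot Q_0$ is isotopic to $Q$ over $F$. By Lemma \ref{torus}, $Q_0$ is then $\Sigma$-isotopic to $T^{-1}\cdot Q$ for every finite closed $\Sigma$.

The structure $T^{-1}\cdot Q$ is defined over $R[\tau^{\pm1}]\subset F$. By Lemma \ref{descent}, it is isotopic to $Q_0$ over that ring. Since $\tau$ is transcendental over $R$, we may set $\tau=1$. This gives an isotopy $\Phi$ from $Q_0$ to $Q$ over $R$.

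The value $\Phi^0$ of $\Phi$ at $q=1$ is an isotopy from $Q_0$ to itself, defined over $\kk$. Then $\Psi=c\circ\Phi\circ(\Phi^0)^{-1}$ has the required properties.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{class}}

Let $S\subset\ZZ^n$ be a semigroup generated by finitely many weights of negative degree. Only finitely many elements of $S$ have degree above any given bound. Put
\[
V_S=\prod_{\theta\in S}V_\theta,\qquad C_S(R')=\prod_{\theta\in S}C_\theta(R').
\]
The space $V_S$ is finite dimensional and nilpotent for each of our $L_\infty$-structures. The dg Lie algebra $C_S(R')$ is complete for the filtration by degree. Its elements are genuine cochains, since $w\ge0$ on $M$. For an $L_\infty$-morphism $\Phi$ we write $\Phi_*\alpha=\sum_k\Phi_k(\alpha,\dots,\alpha)/k!$ for the induced map on Maurer--Cartan elements.

We use the usual straightening rule. Suppose that elements $X_i$ of an algebra satisfy \eqref{eq-qua} with coefficients in $R'$, and that $a-e_i-e_j\in S$ whenever $C_{ij}^a\ne0$. By induction on the degree, $X^aX^b$ is a power of $q$ times $X^{a+b}$, plus an $R'$-combination of the $X^{a+b+\theta}$ with $\theta\in S$. For negative exponents one first multiplies the relations on both sides by $X_j^{-1}$.

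\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Write the Poisson structure as $\pi_0+\pi'$, and let $S$ be generated by its lower weights. The Jacobi identity says that $\pi'$ is a Maurer--Cartan element of $(V_S,Q_0)$. By Theorem \ref{formality} and Lemma-Notation \ref{mu},
\begin{equation}\label{eq-beta}
\beta=\iota_*\big(t\,\Psi_*\pi'\big)\in C_S(R)
\end{equation}
is a Maurer--Cartan element, and $\beta\equiv t\,\iota_1(\pi')$ modulo $t^2$. Hence
\[
a\circ b=a*b+\beta(a,b)
\]
is an associative unital product on $A\otimes R$.

Let $X_i=x_i$ in this algebra. For $j>r$ the element $x_j^{-1}$ is still inverse to $X_j$, since $A$ has no elements of negative degree. The ordered monomial $X^a$ is a power of $q$ times $x^a$, plus terms with weights in $a+S$. So the ordered monomials form an $R$-basis, and $X^a\equiv x^a$ modulo $t$. Since $\rho\iota_1=\mathrm{id}$,
\[
X_i\circ X_j-q^{\lambda_{ij}}X_j\circ X_i=\beta(x_i,x_j)-q^{\lambda_{ij}}\beta(x_j,x_i)\equiv t\,\pi'(x_i,x_j)\pmod{t^2}.
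\]
Thus \eqref{eq-qua} holds with $C_{ij}^a\in tR$ and $(C_{ij}^a/t)|_{q=1}=c_{ij}^a$. Moreover $C_{ij}^a=0$ unless $a-e_i-e_j\in S$.

Only finitely many $C_{ij}^a$ are nonzero. Choose a product $f$ of polynomials $[m]/m$ such that $fC_{ij}^a\in tL$ for all of them. Then $f(1)=1$. Replace $X_i$ by $f^{w(e_i)}X_i$. This multiplies $C_{ij}^a$ by $f^{w(e_i+e_j)-w(a)}$, a positive power of $f$. So the new coefficients lie in $tL$, and the values of $C_{ij}^a/t$ at $q=1$ are unchanged.

By the straightening rule, the $L$-span $\cA$ of the new ordered monomials is a subalgebra. It is a quantum PBW algebra over $L$ with semiclassical limit \eqref{eq-poi}, and it satisfies 1).

For 2), let $y\in A$ be a Casimir element, that is, a $0$-cocycle for $d_0+[\pi',\cdot\,]$. Put $\alpha=\Psi_*\pi'$. The linear part of $\Psi$ twisted by $\pi'$ sends $y$ to a cocycle for $\mu$ twisted by $\alpha$. The differential of $\ell$ twisted by $t\alpha$ is $t$ times that of $\mu$ twisted by $\alpha$, so this is also a cocycle for the former. The linear part of $\iota$ twisted by $t\alpha$ sends it to a Hochschild $0$-cocycle of $\circ$, which is a central element $Y$. All the sums involved are finite, because degrees in $A$ are nonnegative. We have $Y\equiv y$ modulo $t$. Multiplying $Y$ by a product of polynomials $[m]/m$ moves it into $\cA$. \hfill$\square$

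\medskip
\noindent{\bf Proof of Theorem \ref{class}.} Let $R'$ be $R$ or $R/(q-q_0)$.

Maurer--Cartan elements of $(V_S\otimes R',Q_0)$ are the brackets of PBW type with lower weights in $S$. Gauge transformations are the exponentials of vector fields with weights in $S$.

In a PBW algebra over $R'$, identify $x^a$ with $q^{-\sum_{i<j}\lambda_{ij}a_ia_j/2}X^a$. By the straightening rule, the product becomes $*+\beta$ for a Maurer--Cartan element $\beta\in C_S(R')$ and a suitable $S$. If the algebra is quantum, then $\beta$ is divisible by $t$. Conversely, every Maurer--Cartan element of $C_S(R')$ gives a PBW algebra, as in the preceding proof. Gauge transformations are the unital linear maps that differ from the identity by terms with weights in $S$.

An equivalence of brackets or of algebras is determined by finitely many terms, so its weights lie in some $S$. In both cases, therefore, equivalence is gauge equivalence for sufficiently large $S$.

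The morphism $\iota:(V_S\otimes R',\ell)\to C_S(R')$ is a quasi-isomorphism in every weight. By the Goldman--Millson theorem for complete filtered $L_\infty$-algebras \cite{DR}, it induces a bijection on gauge classes. The inverse is induced by $\rho_\infty$.

1) Let $R'=R$. The maps $\iota_*$ and $(\rho_\infty)_*$ preserve divisibility by $t$. So the classes of quantum PBW algebras correspond to the gauge classes for $\ell$ of the elements $t\alpha$, where $\alpha$ is a Maurer--Cartan element for $\mu$.

The gauge flow for $\ell$ generated by a vector field $\zeta$ is given by $\sum_k\ell_{k+1}(\zeta,\gamma,\dots,\gamma)/k!$ at the point $\gamma$. At $\gamma=t\alpha$ this is $t$ times the gauge flow for $\mu$ at $\alpha$. So the flow preserves divisibility by $t$, and $\alpha\mapsto t\alpha$ identifies the gauge classes for $\mu$ with the classes just described.

Finally, $\Psi$ identifies the gauge classes for $\mu$ with those for $Q_0$. The resulting bijection is given by \eqref{eq-beta}, whose semiclassical limit was computed above.

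2) Let $R'=R/(q-q_0)=\kk$, and let $B$ be a PBW algebra over $R'$, with Maurer--Cartan element $\beta_0$. Now $t$ is invertible. Hence
\[
\pi'=(\Psi|_{q=q_0})^{-1}_*\big(t^{-1}(\rho_\infty)_*\beta_0\big)
\]
defines a Poisson bracket $\pi_0+\pi'$ of PBW type over $\kk$. Apply the proof of Theorem \ref{main} to this bracket. At $q=q_0$ the element \eqref{eq-beta} is gauge equivalent to $\beta_0$. The polynomial $f$ does not vanish at $q_0$, so $\cA/(q-q_0)\cA\cong B$. \hfill$\square$

\subsection{Two special cases}

The first gives an intrinsic hypothesis for quadratic brackets.

\begin{corollary}
Let $\kk$ be algebraically closed, and let $\pi$ be a quadratic Poisson structure on $\kk^n$. Suppose that the closure of its $GL_n$-orbit contains a log-canonical structure $\pi_0$ with even integer coefficients. Then $\pi$ has a graded $L$-quantization whose specialization at every $q\in\kk^\times$ is a Koszul noetherian domain with Hilbert series $(1-y)^{-n}$.
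\end{corollary}

\begin{proof}
The orbit of $\pi_0$ is closed, since $\pi_0$ is fixed by a maximal torus. By the Hilbert--Mumford criterion, after a linear change of coordinates $\pi_0$ is the limit of $\pi$ under a one-parameter subgroup. This subgroup fixes $\pi_0$, so we may conjugate it into the diagonal torus inside the stabilizer of $\pi_0$. It then defines a degree function for which $\pi-\pi_0$ has negative degree. Adding a large multiple of the total degree makes this function positive on the generators and leaves the degree of $\pi-\pi_0$ unchanged.

Now Theorem \ref{main} applies, and its part 1) shows that the relations are quadratic. The stated properties lift from the associated graded skew polynomial ring.
\end{proof}

\begin{remark}
Let $A$ be a symmetric integral Poisson-CGL extension with even $\lambda$. In each lower weight, the first and last nonzero coordinates are negative and lie in different positions. This property passes to sums. By 1) of Theorem \ref{main}, the lower terms of the relation between $X_i$ and $X_j$ involve only $X_{i+1},\dots,X_{j-1}$, and the torus acts on $\cA$. So $\cA$ has the form of a symmetric quantum-CGL extension, and the existence theorem of \cite{Mi} is recovered for even $\lambda$. \hfill$\diamond$
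\end{remark}

\begin{remark}
The construction in \cite{Mi} is explicit and needs no square root of $q$. Ours gives no closed formula for the relations, and we do not know whether $q^{1/2}$ can always be avoided when $\lambda$ has odd entries. We also do not claim that $\cA$ specializes at $q=e^\hbar$ to Kontsevich's canonical quantization of the same bracket. \hfill$\diamond$
\end{remark}

\end{document}
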